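# Minimal cutsets in first passage percolation are rough

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give the edges of $\mathbb Z^d$ independent capacities with an atomless law of finite mean, and consider the minimal cutset spanning a flat boundary of size $L$. For $d=2,3,4$ and almost every slope, we prove that almost all of the cutset lies at distance at least $L^{(5-d)/5-o(1)}$ from the plane of its boundary. For $d=3$ and every slope, including the horizontal one, we prove fluctuations of order at least $\sqrt{\log L}$. The same method raises the lower bound on the wandering exponent of planar geodesics from $1/3$ to $3/5$ for typical endpoints. No assumption on the limit shape is made.

## 1. Introduction

### The model

Let $d\ge2$ and $D=d-1$. Write points of $\mathbb Z^d$ as $(x,z)$, with $x\in\mathbb Z^D$ and $z\in\mathbb Z$. The edges carry i.i.d. capacities $t_e\ge0$. **Throughout, their law $F$ has no atoms and has finite mean $m$.** Put $t(E)=\sum_{e\in E}t_e$.

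Let $\Lambda=\Lambda_L=\{-L,\dots,L\}^D$, and let $\Lambda^*$ be its outer vertex boundary. Let $\mathcal E$ be the set of edges with an endpoint in $\Lambda\times\mathbb Z$. For $S\subset(\Lambda\cup\Lambda^*)\times\mathbb Z$, let $\partial S$ be the set of edges of $\mathcal E$ with exactly one endpoint in $S$.

Given $f:\Lambda^*\to\mathbb R$, call $S$ *$f$-admissible* if $\partial S$ is finite and, for $x\in\Lambda^*$, we have $(x,z)\in S$ exactly when $z\le f(x)$. Set
$$T(f)=\min\{t(\partial S): S\text{ is }f\text{-admissible}\}.$$
This is the maximal flow from the lower to the upper part of the lateral boundary of the cylinder. Almost surely there is a unique minimizer $S(f)$ (Lemma 5). The **minimal cutset** is $\Gamma(f)=\partial S(f)$. It is also the ground-state interface of the random-bond Ising ferromagnet.

For $g:\Lambda\to\mathbb R$ and an integer $W\ge1$, the *window* at $x$ is the segment
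$$\{x\}\times[\lfloor g(x)\rfloor-W,\ \lfloor g(x)\rfloor+W].$$
Let $U_x$ be the set of its $2W$ edges, and let $U_A=\bigcup_{x\in A}U_x$. The expected fraction of columns in which the cutset passes within $W$ of $g$ is
$$p_L(f,g,W)=\frac1{|\Lambda|}\sum_{x\in\Lambda}\mathbb P\big(\Gamma(f)\cap U_x\ne\emptyset\big).$$
Write $a_\theta(x)=\theta\cdot x$. Up to lattice symmetries, the slopes $\theta\in[-1,1]^D$ cover all directions.

### What was known

Up to a boundary convention, $T(0)$ is the variable $\tau$ through which Kesten [11] and Théret [19] define the flow constant. Their law of large numbers and large deviation principle, and later results on the macroscopic position of the cutset [6], leave the size of its fluctuations undetermined.

Huse and Henley [10] predicted that disorder makes the interface rough in low dimensions. The predicted exponents are $2/3$, $0.41\pm0.01$ and $0.22\pm0.01$ for $d=2,3,4$; see [7, Table 1]. The best rigorous results I know are these.

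* **$d=2$.** Cutsets are dual geodesics. Their delocalization was proved by Ahlberg and Hoffman [1]. The best lower bound on the wandering exponent of point-to-point geodesics is $1/3$, due to Licea, Newman and Piza [14] and strengthened by Dembin, Elboim and Peled [8]. The larger values $1/2$ and $3/5$ in [14] concern other definitions of the exponent, the latter involving almost-minimizing paths.
* **$d\ge4$.** Bassan, Gilboa and Peled [4] proved that the horizontal cutset $\Gamma(0)$ is localized when $F$ is sufficiently concentrated.
* **$d=3$.** Whether $\Gamma(0)$ is localized is the case of [4, Question 1.6] left entirely open there. Bovier and Külske [5] proved a qualitative form of delocalization for a solid-on-solid approximation, by the Aizenman–Wehr method [2].
* **A harmonic model.** For real-valued surfaces with quadratic energy, Dembin, Elboim, Hadas and Peled [7] proved that a positive fraction of the heights are at least of order $L^{(5-d)/5}$ when $d\le4$. That model has an exact shear identity, which lattice cutsets lack.

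Peled's lecture slides [17] also list joint work with Bassan and Dario on this subject. I have not seen an account of it, and it may overlap with Corollary 3 below. The recently announced absence of bigeodesics [18] concerns $d=2$.

### New results

**Theorem 1 (power-law roughness).** *Let $d\in\{2,3,4\}$ and $\zeta=(5-d)/5$. For every $\varepsilon>0$ there is $C=C(\varepsilon,F)$ such that, for all integers $L,W\ge1$,*
$$\operatorname{Leb}\big\{\theta\in[-1,1]^D:\ p_L(a_\theta,a_\theta,W)>\varepsilon\big\}\le C\,(W/L^{\zeta})^{5/6}.$$

By Borel–Cantelli, for almost every $\theta$ and every $0<\xi<\zeta$, we have $p_L(a_\theta,a_\theta,\lfloor L^\xi\rfloor)\to0$ along $L=2^k$.

The exponents $2/5$ for $d=3$ and $1/5$ for $d=4$ are close to the predicted values. For $d=4$, exceptional slopes cannot be excluded: by [4], $\theta=0$ is one when $F$ is concentrated. For such $F$, the horizontal interface is flat while almost every tilted interface is rough.

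In dimension three no slope is flat.

**Theorem 2 (all boundary conditions in $d=3$).** *Let $d=3$. For every $\varepsilon>0$ there is $c=c(\varepsilon,F)>0$ such that*
$$p_L(f,g,W)\le\varepsilon$$
*whenever $1\le W\le c\sqrt{\log L}$, $\|f\|_\infty\le30L$, and $g$ is any deterministic function.*

**Corollary 3.** *Let $d=3$, let $\Delta\subset\mathbb Z^3$ be finite, and let $x$ be uniform in $\Lambda_L$. The probability that $\mathbf 1_{S(0)}$ is constant on $(x,0)+\Delta$ tends to $1$ as $L\to\infty$. Hence [4, Question 1.6] has a negative answer in dimension three, however weak the disorder.*

The last result concerns ordinary, unrestricted geodesics.

**Theorem 4 (planar geodesics).** *Assume also that $F$ has a finite exponential moment. Let $\gamma(0,v)$ be the geodesic from $0$ to $v$ in first passage percolation on $\mathbb Z^2$. Take $v$ uniform in $\{-L,\dots,L\}^2$ and $s$ uniform in $[0,1]$, independently of each other and of $t$. For every $\varepsilon>0$ there is $c>0$ such that*
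$$\limsup_{L\to\infty}\ \mathbb P\big(\operatorname{dist}(sv,\gamma(0,v))\le cL^{3/5}\big)\le\varepsilon .$$

All these statements average over the position along the cutset. I do not obtain a power law for a prescribed slope.

### Method

To show that the minimizer leaves a slab, we need a nearly optimal competitor that avoids the slab. Lifting the surface by $W$ with vertical walls costs $WL^{D-1}$, which is too much for Theorem 1.

We instead take the lower envelope of $2D$ tilted minimizers, which has the shape of a pyramid. Its expected excess capacity is bounded by second differences of the *finite-volume* mean flow, with no error term (Lemma 8). Averaging over the slope gives the elastic cost $W^2L^{D-2}$. The remaining step, raising capacities in the slab, is a standard perturbation argument in the spirit of [14, 8, 7].

For Theorem 2 we do use vertical walls, whose expected cost is controlled by mass transport. We place them along a multiscale curve of the kind introduced by Leighton and Shor [13], and used by Ding and Wirth [9] for the random-field Ising model.

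## 2. Preliminaries

Constants may depend on $d$ and $F$. Call $f$ *moderate* if $\|f\|_\infty\le10dL$.

Given $\alpha$ with $\eta=F([0,\alpha])\in(0,1/2]$, call an edge *low* if $t_e\le\alpha$ and *high* otherwise. Let $F_{\rm low}$ and $F_{\rm high}$ be the two conditional laws. Since $F$ has no atoms, $\eta$ can be taken arbitrarily small, and
$$\chi:=\alpha-\mathbb E[t_e\mid e\text{ low}]>0,\qquad \mathbb E[t_e\mid e\text{ high}]\le2m. \tag{1}$$

**Lemma 5.** *For every $f$, almost surely there is a unique minimizer. For moderate $f$:*

*(a) $\mathbb E|\Gamma(f)|\le C_0|\Lambda|$.*

*(b) For every $\varepsilon>0$ there is $\alpha$, independent of $f$ and $L$, such that for large $L$ the expected number of low edges in $\Gamma(f)$ is at most $\varepsilon|\Lambda|$.*

*Proof.* This is a Peierls argument. Call two edges adjacent if they lie in a common unit square. Extend each admissible $S$ to $\mathbb Z^d$ by taking $\{z\le0\}$ in the remaining columns. Outside $\mathcal E$, the edge boundary of the extension depends only on $f$. Let $\mathcal R$ be the set of edges of $\mathcal E$ adjacent to this outside part. Then $|\mathcal R|\le CL^{D-1}(\|f\|_\infty+1)$.

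Call $S$ *reduced* if every component of $\partial S$ meets $\mathcal R$. A component that misses $\mathcal R$ meets every unit square in an even number of edges. It is therefore the edge boundary of a set $V\subset\mathbb Z^d$, which we may take finite because $d\ge2$. Columns outside $\Lambda$ contain no edge of the component, so $V\subset\Lambda\times\mathbb Z$. Replacing $S$ by $S\triangle V$ deletes the component. Since capacities are almost surely positive, only reduced sets can be minimizers.

The set $S$ is determined by $\partial S$. Exploring $\partial S$ from $\mathcal R$ shows that at most $2^{|\mathcal R|+Cn}$ reduced sets have $|\partial S|=n$. Always $n\ge|\Lambda|$, so for moderate $f$ this count is at most $e^{Cn}$.

Fix $\kappa\in(0,1)$. If $\eta$ is small enough, then
$$\mathbb P\big(\text{some reduced }S\text{ with }|\partial S|=n\text{ has at least }\kappa n\text{ low edges in }\partial S\big)\le e^{Cn}2^n\eta^{\kappa n}\le e^{-n}. \tag{2}$$
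For general $f$, the same bound holds up to a factor independent of $n$.

Take $\kappa=1/2$ and a corresponding threshold $\alpha_0>0$. By Borel–Cantelli, all but finitely many reduced sets satisfy $t(\partial S)\ge\alpha_0|\partial S|/2$. So the minimum is attained. It is unique because $F$ has no atoms.

For moderate $f$, the competitor equal to $\{z\le0\}$ over $\Lambda$ gives $\mathbb ET(f)\le C|\Lambda|$. By (2),
$$\mathbb E|\Gamma(f)|\le \frac{2}{\alpha_0}\mathbb ET(f)+\sum_n ne^{-n},$$
which proves (a). Likewise, the expected number of low edges is at most $\kappa\,\mathbb E|\Gamma(f)|+\sum_n ne^{-n}$. Taking $\kappa$ small proves (b). ∎

Checking edge by edge gives the submodular inequality
$$t(\partial(S\cap S'))+t(\partial(S\cup S'))\le t(\partial S)+t(\partial S'). \tag{3}$$
If $S$ is $f$-admissible and $S'$ is $f'$-admissible, then $S\cap S'$ is $(f\wedge f')$-admissible and $S\cup S'$ is $(f\vee f')$-admissible. Together with uniqueness, this gives
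$$T(f\wedge f')+T(f\vee f')\le T(f)+T(f'),\qquad f\le f'\ \Longrightarrow\ S(f)\subset S(f'). \tag{4}$$

We also use *shift invariance*: translating the capacities upward by an integer $k$ preserves their law, and carries the minimizer for $f$ to the minimizer for $f+k$.

**Lemma 6.** *Let $S_k=S(f+k)$. Let $x\in\Lambda$, let $x'$ be a neighbour of $x$, and put $e_z=\{(x,z),(x',z)\}$. For every integer $H\ge1$,*
$$\mathbb E\sum_z\mathbf 1_{\{(x,z)\in S_H\setminus S_0\}}\le H,\qquad \mathbb E\sum_z t_{e_z}\mathbf 1_{\{(x,z)\in S_H\setminus S_0\}}\le mH .$$

*Proof.* The sets $S_k$ increase with $k$, so it suffices to treat $H=1$. By shift invariance, the second expectation equals
$$\sum_z\mathbb E\big[t_{e_0}\mathbf 1_{\{(x,0)\in S_{1-z}\setminus S_{-z}\}}\big].$$
These events are disjoint, so the sum is at most $m$. The first bound is proved in the same way. ∎

## 3. Proof of Theorem 1

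### 3.1 Convexity of the mean flow

The function $s\mapsto\mathbb ET(f+s)$ is $1$-periodic. Define
$$G(f)=\int_0^1\mathbb ET(f+s)\,ds .$$
Then $G(f+c)=G(f)$ for every real constant $c$.

**Lemma 7.** *The function $G$ is convex on $\mathbb R^{\Lambda^*}$, and $|G(f)-G(f')|\le m\sum_{x\in\Lambda^*}|f(x)-f'(x)|$.*

This is an instance of L-convexity in the sense of Murota [16]. We include the short proof.

*Proof.* Lovász's theorem [15] says that if $\varphi$ is a submodular function on the subsets of a finite set $N$, then $r\mapsto\int_0^1\varphi(\{i:r_i\ge u\})\,du$ is convex on $[0,1]^N$.

Fix $n\in\mathbb Z^{\Lambda^*}$ and take $\varphi(X)=\mathbb ET(n+\mathbf 1_X)$, which is submodular by (4). Since $T(f)$ depends only on $\lfloor f\rfloor$, the integral equals $G(n+r)$. So $G$ is convex on each unit cube of the lattice.

For any $f$, some translate $f+c$ lies in the interior of such a cube. Thus $G$ is convex near every point, and hence convex.

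Each vertex over $\Lambda^*$ belongs to exactly one edge of $\mathcal E$. Changing its side therefore changes $\mathbb ET$ by at most $m$. The Lipschitz bound follows from $\int_0^1|\lfloor u+s\rfloor-\lfloor u'+s\rfloor|\,ds=|u-u'|$. ∎

### 3.2 A cheap pyramid

Fix $\theta$ and $\delta>0$, and write $a=a_\theta$. For each of the $2D$ indices $i=(j,\pm)$, put
$$f_i(x)=a(x)+\delta\,(L+1\pm x_j).$$
Since $\|x\|_\infty=L+1$ on $\Lambda^*$, we have $\min_if_i=a$ there. Therefore
$$P_s=\bigcap_iS(f_i+s)$$
is $(a+s)$-admissible. Also $\partial P_s\subset\bigcup_i\Gamma(f_i+s)$.

**Lemma 8.**
$$\int_0^1\mathbb E\big[t(\partial P_s)-T(a+s)\big]ds\ \le\ \sum_{j=1}^D\big[G(a_{\theta+\delta e_j})+G(a_{\theta-\delta e_j})-2G(a_\theta)\big].$$

*Proof.* By Lemma 7 there is an affine function $\lambda\le G$ on $\mathbb R^{\Lambda^*}$ with $\lambda(a)=G(a)$. Since $\lambda(a+c)\le G(a)$ for every real $c$, the function $\lambda$ is unchanged by adding constants.

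For a nonempty set $X$ of indices, let
$$f_X=\min_{i\in X}f_i,\qquad S_{X,s}=\bigcap_{i\in X}S(f_i+s),\qquad \operatorname{ex}(X)=\int_0^1\mathbb E\,t(\partial S_{X,s})\,ds-\lambda(f_X).$$
The set $S_{X,s}\cup S(f_i+s)$ is $((f_X\vee f_i)+s)$-admissible. Its expected capacity, integrated over $s\in[0,1]$, is therefore at least
$$G(f_X\vee f_i)\ge\lambda(f_X\vee f_i)=\lambda(f_X)+\lambda(f_i)-\lambda(f_X\wedge f_i).$$
By (3), it follows that $\operatorname{ex}(X\cup\{i\})\le\operatorname{ex}(X)+\operatorname{ex}(\{i\})$.

For the full index set, $\operatorname{ex}$ is the left side of the lemma. By induction it is at most $\sum_i[G(f_i)-\lambda(f_i)]$. Finally, $G(f_{j,\pm})=G(a_{\theta\pm\delta e_j})$, and
$$\lambda(f_{j,+})+\lambda(f_{j,-})=2\lambda\big(a+\delta(L+1)\big)=2G(a).\qquad∎$$

Now take $\theta$, $s$ and $\delta$ independent and uniform in $[-1,1]^D$, $[-1,1]$ and $[\delta_0,2\delta_0]$, where $0<\delta_0\le1$. Write $\langle\cdot\rangle$ for the average over these parameters. Centre the windows at $g=a_\theta$, and set
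$$\Lambda'=\{x\in\Lambda:\|x\|_\infty\le(1-\varepsilon)L\}.$$

**Lemma 9.**
$$\big\langle\mathbb E[t(\partial P_s)-T(a+s)]\big\rangle\le C\delta_0^2|\Lambda|,\qquad \big\langle\mathbb E|\partial P_s\cap U_{\Lambda'}|\big\rangle\le\frac{CW}{\varepsilon\delta_0L}|\Lambda| .$$

*Proof.* For a $K$-Lipschitz function $h$ on $\mathbb R$, telescoping gives
$$\int_{-1}^1[h(u+\delta)+h(u-\delta)-2h(u)]\,du\le2K\delta^2.$$
By Lemma 7, $\theta\mapsto G(a_\theta)$ is $C|\Lambda|$-Lipschitz. The integrand in Lemma 8 is $1$-periodic in $s$, so the first bound follows.

For the second bound, define a measure on $\mathbb R$, for each slope $\theta'$ and each $x\in\Lambda$, by
$$\pi_{\theta',x}(B)=\int_0^1\mathbb E\,\#\big\{z:\ \{(x,z),(x,z+1)\}\in\Gamma(a_{\theta'}+r),\ \ z-\theta'\cdot x-r\in B\big\}\,dr .$$
The integrand is $1$-periodic in $r$. By Lemma 5, $\sum_x\pi_{\theta',x}(\mathbb R)\le C_0|\Lambda|$ when $\|\theta'\|_\infty\le3$.

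Fix $i=(j,\pm)$ and $x\in\Lambda'$, and put $b_x=L+1\pm x_j\ge\varepsilon L$. The plane $f_i+s$ has slope $\theta'=\theta\pm\delta e_j$. Relative to this plane, the lower endpoint of any edge of $U_x$ has height in
$$B_\delta=[-\delta b_x-3W,\ -\delta b_x+3W].$$
The average over $s$ of $\mathbb E|\Gamma(f_i+s)\cap U_x|$ is therefore at most $\pi_{\theta',x}(B_\delta)$. Averaging next over $\theta$ gives at most
$$\int_{[-3,3]^D}\pi_{\theta',x}(B_\delta)\,d\theta'.$$
A given real number lies in $B_\delta$ with probability at most $6W/(\varepsilon\delta_0L)$. Average over $\delta$, then sum over $x$ and $i$. ∎

### 3.3 Raising capacities

The next lemma applies to both cutsets and paths.

**Lemma 10.** *Let $\mathcal A$ be a countable family of finite edge sets. Suppose that $T=\min_{E\in\mathcal A}t(E)$ is integrable and is almost surely attained at a unique $\Gamma$. Let $\Gamma'\in\mathcal A$ be any measurable function of $t$. Let $U$ be a deterministic set of $n\ge1$ edges, and let $Z$ be the number of high edges in $\Gamma\cap U$. Then, for $0<\varepsilon<1$ and $N>0$,*
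$$\mathbb E\min(Z,N)\le\varepsilon N+\frac1{\eta\chi}\Big(\frac{\sqrt n}{\varepsilon}\,\mathbb E[t(\Gamma')-T]+2m\,\mathbb E|\Gamma'\cap U|\Big).$$

*Proof.* Let $q=\varepsilon/\sqrt n$. Form $\tilde t\ge t$ by resampling each low edge of $U$ from $F_{\rm high}$, independently with probability $q$.

For $e\in U$, the density of the law of $\tilde t_e$ with respect to $F$ has second moment $1+q^2\eta/(1-\eta)\le1+q^2$. So the law of $\tilde t$ is absolutely continuous with respect to that of $t$. Their total variation distance is at most $\frac12(e^{\varepsilon^2}-1)^{1/2}\le\varepsilon$. Marking quantities computed from $\tilde t$ with a tilde, we get
$$\mathbb E\min(Z,N)\le\varepsilon N+\mathbb E\tilde Z .$$

Using $\Gamma'$ as a competitor for $\tilde t$, and then (1), gives
$$\mathbb E\tilde T\le\mathbb E\,t(\Gamma')+2mq\,\mathbb E|\Gamma'\cap U| .$$

Given $\tilde t$, an edge of $U$ that is high for $\tilde t$ was resampled with probability $\eta q/(1-\eta+\eta q)\ge\eta q$. In that case its old capacity has law $F_{\rm low}$. Hence $\mathbb E[\tilde t_e-t_e\mid\tilde t]\ge\eta\chi q$ for such an edge, and
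$$\mathbb ET\le\mathbb E\,t(\tilde\Gamma)\le\mathbb E\tilde T-\eta\chi q\,\mathbb E\tilde Z .$$
Combining the three displays proves the lemma. ∎

### 3.4 Conclusion

It suffices to prove Theorem 1 for small $\varepsilon$, with threshold $(4D+5)\varepsilon$ in place of $\varepsilon$. Since $p_L$ increases with $W$, after enlarging $C$ we may assume that $L$ is large and $1/\varepsilon\le W\le L^\zeta$. Put
$$\omega=W/L^\zeta,\qquad\delta_0=\omega^{-5/6}\,W/L=\omega^{1/6}L^{\zeta-1}\le1.$$

Choose $\alpha$ by Lemma 5(b). Apply Lemma 10 to $\Gamma(a+s)$, with $\Gamma'=\partial P_s$, $U=U_{\Lambda'}$ and $N=|\Lambda|$.

The number of windows met by $\Gamma(a+s)$ is at most $|\Lambda\setminus\Lambda'|+\min(Z,|\Lambda|)$ plus the number of its low edges. Also $|\Lambda\setminus\Lambda'|\le2D\varepsilon|\Lambda|$. Thus
$$p_L(a+s,a,W)\le(2D+2)\varepsilon+X(\theta,s,\delta),$$
where $X\ge0$ and, by Lemma 9,
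$$\langle X\rangle\le C_\varepsilon\Big(\sqrt{WL^D}\,\delta_0^2+\frac W{\delta_0L}\Big)=2C_\varepsilon\,\omega^{5/6}.$$
The last equality uses $5\zeta/2=2-D/2$.

It remains to remove the offset $s$. For $s\in[0,1]$, (4) gives
$$S(a+s-1)\subset S(a)\subset S(a+s).$$
Suppose that $\Gamma(a)$ meets $U_x$ and neither of the other two cutsets does. Then all $2W+1$ vertices of the window lie in $S(a+s)\setminus S(a+s-1)$. By Lemma 6, this has probability at most $1/(2W+1)\le\varepsilon$. Therefore
$$p_L(a,a,W)\le(4D+5)\varepsilon+X(\theta,s,\delta)+X(\theta,s-1,\delta).$$
Average over $s\in[0,1]$ and $\delta$, and apply Markov's inequality in $\theta$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2 and Corollary 3

Let $d=3$, and suppose that $p_L(f,g,W)>\varepsilon$. We show that $W\ge c_\varepsilon\sqrt{\log L}$ for all $L\ge L_0(\varepsilon,F)$. This suffices, because for small $c$ the condition $1\le W\le c\sqrt{\log L}$ forces $L\ge L_0$.

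Write $S_k=S(f+k)$ and $\Gamma_k=\partial S_k$. Choose $\alpha$ by Lemma 5(b), applied with $\varepsilon/2$. Let $Y_x$ be the indicator that $\Gamma_0\cap U_x$ contains a high edge. Then
$$\sum_{x\in\Lambda}\mathbb EY_x\ge\varepsilon|\Lambda|/2. \tag{5}$$

### Step 1. A signed perturbation that preserves the law

Fix $\rho>2$ with $(\rho-2)^{-2}\le\varepsilon/8$. Let $U$ be a set of $n$ edges, and let $K$ be the number of its low edges. Let $K'$ be an independent Binomial$(n,\eta)$ variable. Given a sign $\sigma$, perform the following operation.

Do nothing unless both $K$ and $K'$ lie within $\rho\sqrt n$ of $\eta n$. If they do:

* for $\sigma=+1$, choose $(K'-K)_+$ high edges of $U$ uniformly and resample them from $F_{\rm low}$;
* for $\sigma=-1$, choose $(K-K')_+$ low edges of $U$ uniformly and resample them from $F_{\rm high}$.

For large $n$, the following hold with constants $c_1,C_1>0$ depending only on $\varepsilon$ and $F$.

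**(P1)** *If $\sigma$ is an independent fair sign, the new capacities are i.i.d. with law $F$.*

On an event symmetric in $(K,K')$, the new number of low edges is the maximum or the minimum of $K,K'$ with equal probability. Off this event it is $K$. So it is Binomial$(n,\eta)$. The new set of low edges is exchangeable. Given this set, the capacities are independent, with laws $F_{\rm low}$ and $F_{\rm high}$.

**(P2)** *For $\sigma=-1$, given $t$, the expected increase of each capacity is at most $C_1/\sqrt n$.*

Indeed, a low edge is selected with probability at most $2\rho\sqrt n/(\eta n/2)$, and (1) applies.

**(P3)** *For $\sigma=+1$, no capacity increases. The event $\{|K-\eta n|\le(\rho-2)\sqrt n\}$ has probability at least $1-\varepsilon/8$. On this event, given $t$, the expected decrease of each high capacity in $U$ is at least $c_1/\sqrt n$.*

The probability bound is Chebyshev's inequality. By the central limit theorem, $K'-\eta n\in[(\rho-1)\sqrt n,\rho\sqrt n]$ with probability bounded below. In that case each high edge is selected with probability at least $1/\sqrt n$. A selected edge loses at least $\chi$ on average.

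### Step 2. A translate that avoids the windows

Fix an integer $M\ge16C_0C_1/(c_1\varepsilon)$. The downward translates of $U_\Lambda$ by $2W,4W,\dots,2MW$ are disjoint edge sets. By shift invariance and Lemma 5(a), one of these heights $H\le2MW$ satisfies
$$\sum_{x\in\Lambda}\mathbb E|\Gamma_H\cap U_x|\le C_0|\Lambda|/M. \tag{6}$$

### Step 3. A random region

Put
$$J=\lfloor\tfrac14\log_{16}L\rfloor,\qquad \ell=16^{2J}\le\sqrt L,\qquad \ell_j=16^{-j}\ell,\qquad\beta=J^{-1/2}.$$
For $0\le j<J$ and $0\le i<16^j$, let $I_{ji}=[i\ell_j,(i+1)\ell_j]$. Let $\sigma_{ji}$ be independent fair signs, independent of $t$. For $0\le k\le J$, define
$$\phi_k(u)=\beta\sum_{j<k}\sum_i\sigma_{ji}\operatorname{dist}(u,\mathbb R\setminus I_{ji}).$$
Define a region $A$ and *cores* $Q_{ji}$ in $\mathbb Z^2$ by
$$A=\{x:\ 0\le x_1\le\ell,\ -\ell\le x_2\le\phi_J(x_1)\},$$
$$Q_{ji}=\{x:\ x_1\text{ is in the middle half of }I_{ji},\ \ |x_2-\phi_j(x_1)|\le\beta\ell_j/8\}.$$
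All these sets lie in $[-\ell,\ell]^2$. The core $Q_{ji}$ depends only on the signs of generations before $j$.

**(G1)** *The cores are disjoint. If $\sigma_{ji}=+1$ then $Q_{ji}\subset A$. If $\sigma_{ji}=-1$ then $Q_{ji}\cap A=\emptyset$.*

On the middle half of $I_{ji}$ we have $\sigma_{ji}(\phi_{j+1}-\phi_j)\ge\beta\ell_j/4$. So $Q_{ji}$ lies at least $\beta\ell_j/8$ below the graph of $\phi_{j+1}$ if $\sigma_{ji}=+1$, and at least that far above it otherwise.

For $k>j$, we have $|\phi_k-\phi_{j+1}|\le\beta\ell_j/30$. Cores of later generations have half-width at most $\beta\ell_j/128$ in the $x_2$ direction. Since $1/30+1/128<1/8$, they miss $Q_{ji}$, and the graph of $\phi_J$ passes on the stated side of it. Cores of the same generation have disjoint ranges of $x_1$.

**(G2)** *We have $|Q_{ji}|\ge\beta\ell_j^2/16$, and hence $\sum_{j,i}|Q_{ji}|^{1/2}\ge\ell J^{3/4}/4$.*

This follows by counting lattice points, since $\beta\ell_j\to\infty$ uniformly in $j<J$.

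**(G3)** *The expected number of edges of $\mathbb Z^2$ leaving $A$ is at most $10\ell$.*

For an integer $u$, the increment $\phi_J(u+1)-\phi_J(u)$ is a sum of $J$ independent symmetric terms, each of size at most $\beta$. Its expected absolute value is therefore at most $1$. The expected perimeter is then at most $4(\ell+1)+2\ell$.

Finally, let $y$ be independent and uniform in $\Lambda_{L-2\ell}$. We use the translates $A+y$ and $Q_{ji}+y$.

### Step 4. A new environment and a competitor

Given $y$ and the signs, apply the operation of Step 1 to each edge set $U_{Q_{ji}+y}$. Use the sign $\sigma_{ji}$ and independent auxiliary randomness. Call the resulting capacities $\hat t$.

*The capacities $\hat t$ are i.i.d. with law $F$.* To see this, fix $y$. Given the signs, the restrictions of $\hat t$ to these disjoint edge sets and to their complement are independent. The signs of the last generation affect the position of no core. By (P1), averaging over them gives the same law as omitting the last generation of operations. Repeat this argument generation by generation.

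Let $\hat S$ equal $S_0$ over $A+y$ and $S_H$ elsewhere. Both minimizers are computed from the original capacities $t$. The set $\hat S$ is $(f+H)$-admissible, and $\hat t$ has the law of $t$. Therefore
$$\mathbb E\,\hat t(\partial\hat S)\ge\mathbb ET(f+H). \tag{7}$$

### Step 5. The cost of the wall

Condition on $y$ and the signs, which are independent of $t$. There are three kinds of edges.

* On edges with no endpoint over $A+y$, the set $\partial\hat S$ agrees with $\Gamma_H$.
* On edges with both endpoints over $A+y$, it agrees with $\Gamma_0$. By shift invariance, $\Gamma_0$ and $\Gamma_H$ have the same expected capacity on these edges.
* An edge $\{(x,z),(x',z)\}$ with $x\in A+y$ and $x'\notin A+y$ can lie in $\partial\hat S\setminus\Gamma_H$ only if $(x,z)\in S_H\setminus S_0$.

By Lemma 6 and (G3), $\mathbb E\,t(\partial\hat S)\le\mathbb ET(f+H)+10mH\ell$. With (7), this gives
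$$\mathbb E\big[t(\partial\hat S)-\hat t(\partial\hat S)\big]\le20mMW\ell. \tag{8}$$

### Step 6. The gain from the cores

Fix a core $Q=Q_{ji}$, and put $n=2W|Q|$. By (G2), $n$ is large. Condition again on $y$ and the signs.

If $\sigma_{ji}=+1$, then $\partial\hat S$ agrees with $\Gamma_0$ on $U_{Q+y}$, by (G1). By (P3), these edges contribute at least
$$\frac{c_1}{\sqrt n}\sum_{x\in Q}\big(\mathbb EY_{x+y}-\varepsilon/8\big)$$
to the left side of (8).

If $\sigma_{ji}=-1$, then $\partial\hat S$ agrees with $\Gamma_H$ on $U_{Q+y}$. By (P2), the contribution is at least
$$-\frac{C_1}{\sqrt n}\sum_{x\in Q}\mathbb E|\Gamma_H\cap U_{x+y}| .$$

The variables $Q$, $\sigma_{ji}$ and $y$ are independent. For fixed $x\in Q$, the point $x+y$ is uniform on a subset of $\Lambda$ of size $(1-o(1))|\Lambda|$. Average over $y$ and $\sigma_{ji}$, and use (5) and (6). For large $L$, the contribution of $Q$ is at least
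$$\frac{|Q|}{2\sqrt n}\Big(\frac{c_1\varepsilon}4-\frac{2C_0C_1}M\Big)\ge\frac{c_1\varepsilon}{16}\sqrt{\frac{|Q|}{2W}} .$$

Sum over the cores using (G2), and compare with (8):
$$\frac{c_1\varepsilon}{64}\,\frac{\ell J^{3/4}}{\sqrt{2W}}\le20mMW\ell .$$
Hence $J\le C_\varepsilon W^2$. Since $J$ is of order $\log L$, Theorem 2 follows. ∎

**Proof of Corollary 3.** Let $\Delta\subset[-r,r]^3$. Take $f=g=0$ and $W=\lfloor(\log L)^{1/4}\rfloor$. Let $L$ be large, and suppose that $x\in\Lambda_{L-r}$ and $\mathbf 1_{S(0)}$ is not constant on $(x,0)+\Delta$. Among the columns within sup-distance $r$ of $x$, one of two things happens:

* some window contains an edge of $\Gamma(0)$; or
* two adjacent windows lie on opposite sides, and so are joined by $2W+1$ edges of $\Gamma(0)$.

By Lemma 5(a), the expected fraction of such $x$ is at most $C_r\big(p_L(0,0,W)+1/W\big)$. This tends to $0$ by Theorem 2. ∎

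## 5. Proof of Theorem 4

Let $T(u,w)$ be the passage time, and let $\mu$ be the time constant. It is a norm with the symmetries of the lattice.

We use two classical estimates, valid under our assumptions. Kesten [12] proved that
$$\mathbb P\big(|T(0,w)-\mathbb ET(0,w)|\ge r|w|^{1/2}\big)\le Ce^{-cr}\qquad\text{for }r\le c|w|.$$
Alexander [3] proved that
$$0\le\mathbb ET(0,w)-\mu(w)\le C|w|^{1/2}\log(2+|w|).$$
Combine these with the exponential moment bound at distances below $L^{1/2}$. For every fixed $B$, with probability $1-O(L^{-10})$,
$$|T(u,w)-\mu(w-u)|\le L^{0.55}\qquad\text{for all lattice points }u,w\in[-BL,BL]^2. \tag{9}$$

There are at most $4^n$ self-avoiding paths of length $n$ from a given point, so the argument of Lemma 5 applies to paths. It gives $\mathbb E|\gamma(0,v)|\le C|v|$. For suitable $\alpha$ and large $|v|$, it also shows that $\gamma(0,v)$ has at most $\varepsilon|v|$ low edges in expectation. Together with (9), it shows that geodesics between points at distance $O(L)$ have length $O(L)$ with probability $1-O(L^{-10})$.

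It suffices to obtain the bound $O(\varepsilon)$ in the theorem, for small $\varepsilon$. By symmetry, at a cost $O(\varepsilon)$, we may take $v$ uniform in
$$V=\{v\in\mathbb Z^2:\ \varepsilon L\le v_2\le v_1-\varepsilon L,\ \ v_1\le L\}.$$
Put $W=cL^{3/5}$ and $b=(-1,2)$. Let $k$ be an independent uniform integer in $[k_0,2k_0)$, where $k_0=\lceil RW\rceil$. The constants $R$ and $c$ are chosen at the end. Let $U_v$ be the set of edges with an endpoint within distance $3W$ of the segment $[\varepsilon v,(1-\varepsilon)v]$. Then $|U_v|\le CWL$.

### Two geodesics that cross

Let $\gamma^+=\gamma(0,v+kb)$ and $\gamma^-=\gamma(kb,v)$. We claim that they share a vertex with probability $1-O(L^{-10})$.

For large $L$, each displacement $v'=v\pm kb$ satisfies $0<v'_2<v'_1$. Choose a vector $\lambda$ with $\lambda\cdot w\le\mu(w)$ for all $w$ and $\lambda\cdot v'=\mu(v')$. The symmetries of $\mu$ give $\lambda_1\ge\lambda_2\ge0$ and $\mu(b)\ge2\lambda_1+\lambda_2$. Hence $|\lambda\cdot b|\le\lambda_1\le\mu(b)/2$, and
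$$\mu(rb)+\mu(v'-rb)-\mu(v')\ge|r|\,\mu(b)/2\qquad(r\in\mathbb R).$$

By (9), each geodesic therefore meets the line $\mathbb Rb$ only within $O(L^{0.55})=o(k)$ of its starting point. Likewise, it meets $v+\mathbb Rb$ only within $o(k)$ of its endpoint. So the two geodesics contain crossings of the strip between these lines whose endpoints are in opposite orders. These crossings intersect, which proves the claim.

### The competitor and its cost

If the geodesics meet, follow $\gamma^+$ from $0$ to a common vertex, then follow $\gamma^-$ to $v$, and erase loops. Call the result $\gamma'$. If they do not meet, put $\gamma'=\gamma(0,v)$.

In the first case, the two unused pieces join $kb$ to $v+kb$. Thus
$$t(\gamma')+T(kb,v+kb)\le T(0,v+kb)+T(kb,v).$$
Put $h(v)=\mathbb ET(0,v)$, which is a Lipschitz function. Using Cauchy–Schwarz on the exceptional event, we get
$$\mathbb E[t(\gamma')-T(0,v)]\le h(v+kb)+h(v-kb)-2h(v)+O(1).$$
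The set $V$ is a union of $O(L)$ lattice intervals in direction $b$. On each of them, the sum of these second differences telescopes to $O(k^2)$. Writing $\langle\cdot\rangle$ for the average over $v$ and $k$, we obtain
$$\big\langle\mathbb E[t(\gamma')-T(0,v)]\big\rangle\le Ck_0^2/L+O(1). \tag{10}$$

### The competitor avoids $U_v$

Fix $v'$ and an edge $e$, and let $w$ be an endpoint of $e$. Suppose that $v=v'\mp kb$ lies in $V$ and that $e\in U_v$. Then, for large $L$,
$$|\det(w,v')\mp k\det(w,b)|\le CWL,\qquad|\det(w,b)|\ge\varepsilon^2L .$$
At most $C_\varepsilon W$ values of $k$ satisfy these conditions. Changing variables from $(v,k)$ to $(v',k)$ therefore gives
$$\big\langle\mathbb E|\gamma(0,v\pm kb)\cap U_v|\big\rangle\le C_\varepsilon LW/k_0 .$$
The plus sign bounds the overlap of $\gamma^+$. The map $w\mapsto v-w$ preserves $U_v$, so the minus sign bounds that of $\gamma^-$. Hence
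$$\big\langle\mathbb E|\gamma'\cap U_v|\big\rangle\le C_\varepsilon L/R+O(1). \tag{11}$$

### Conclusion

Write $\gamma=\gamma(0,v)$. If $s\in[\varepsilon,1-\varepsilon]$ and $\operatorname{dist}(sv,\gamma)\le W$, then at least $W$ edges of $\gamma$ lie in the ball of radius $3W$ about $sv$. A given edge lies in this ball for a set of $s$ of measure at most $6W/|v|$. So the set of such $s$ has measure at most
$$\min\big(1,\ 6|\gamma\cap U_v|/|v|\big).$$

Apply Lemma 10 to the self-avoiding paths from $0$ to $v$, with $\Gamma'=\gamma'$, $U=U_v$ and $N=|v|$. Using (10), (11) and the bound on low edges, we get
$$\mathbb P\big(\operatorname{dist}(sv,\gamma)\le W\big)\le14\varepsilon+C_\varepsilon\big(R^2c^{5/2}+R^{-1}\big)+o(1).$$
Choose $R$ large, and then $c$ small. This proves Theorem 4. ∎
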